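\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[NULL FOLIATIONS AND ABUNDANCE]{Null foliations, real analytic metrics and abundance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a line bundle with a real analytic metric of semipositive curvature on a compact K\"ahler manifold $X$ with finite fundamental group. We show that $L$ is abundant if and only if the null foliation of its curvature is holomorphic, and that this is always the case when $aL-K_X$ is nef for some $a\geq 0$. No bigness is assumed, and $K_X$ need not be pseudo-effective. As a consequence, $X$ carries a real analytic K\"ahler metric of nonnegative Ricci curvature if and only if $-K_X$ is semiample.
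\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\noindent A nef line bundle $L$ on a connected compact K\"ahler manifold $(X,\omega)$ of dimension $n$ is called \textit{abundant} if its Kodaira--Iitaka dimension $\kappa(L)$ equals its numerical dimension
\[ \nu(L)=\max\{j : c_1(L)^j\cdot\omega^{n-j}>0\}. \]
Eckl \cite{Eck05} proposed to explain the failure of abundance geometrically, by a foliation along which $L$ is numerically trivial and whose leaves are not the fibers of a map. This raises two questions. When is there such a holomorphic foliation of codimension exactly $\nu(L)$? And what forces its leaves to close up? We study both questions in the following setting, where there is a natural candidate.

\begin{Def}
Let $\theta$ be a closed real analytic semipositive $(1,1)$-form on $X$, let $q$ be its maximal rank, and let $X^\circ=\{\theta^q\neq0\}$. The \textbf{null foliation} of $\theta$ is the foliation $\cF=\ker\theta$ on $X^\circ$. It is called \textbf{holomorphic} if $\ker\theta$ is a holomorphic subbundle of $T_X$ on some nonempty open subset of $X^\circ$.
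\end{Def}

\noindent The leaves of $\cF$ are complex submanifolds, but they need not vary holomorphically \cite{BK77}. If $\theta$ is the curvature of a metric on $L$, then $q=\nu(L)$ and $L$ is flat along the leaves. Every semiample line bundle has a real analytic metric of semipositive curvature. Our main result goes in the opposite direction.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold with finite fundamental group, and let $L$ be a line bundle on $X$ with a real analytic metric of semipositive curvature. Suppose that for some $a\geq0$
\begin{itemize}
\item[(i)] $aL-K_X$ is nef, or
\item[(ii)] $X$ is projective and $aL-(K_X+\Delta)$ is nef, where $\Delta$ is an effective $\Q$-divisor such that $(X,\Delta)$ is log canonical.
\end{itemize}
Then $L$ is abundant, and the null foliation is its Kodaira--Iitaka fibration.
\end{thm}

\noindent When $K_X$ is pseudo-effective, numerical semiampleness in case (i) has recently been announced without any assumption on metrics \cite{OAI26a}. The interest of Theorem~\ref{main} lies in the remaining case, where that statement is false. Indeed, blow up nine very general points on a smooth plane cubic. Then $\kappa(-K_X)=0<1=\nu(-K_X)$, although $-K_X$ has a $C^\infty$ metric of semipositive curvature by the theorem of Chen, Filip, Sun, Tosatti and Zhang \cite{CFSTZ26}. Brunella \cite{Bru10} showed that on these surfaces no such metric is real analytic. We obtain a complete version of his result in all dimensions.

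\begin{thm}\label{ricci}
A compact K\"ahler manifold $X$ with finite fundamental group carries a real analytic K\"ahler metric with $\operatorname{Ric}\geq0$ if and only if $-K_X$ is semiample.

More generally, let $X$ be any compact K\"ahler manifold with $\operatorname{Ric}\geq 0$, and let $Z$ be the rationally connected factor of its universal cover. Then $X$ carries a real analytic K\"ahler metric with $\operatorname{Ric}\geq0$ if and only if $-K_Z$ is semiample.
\end{thm}

\noindent For comparison, the conclusion announced for $C^\infty$ metrics on projective manifolds is $\kappa(-K_X)\geq0$ \cite{OAI26b}. We do not use any of these recent results.

Theorem~\ref{main} comes from answers to the two questions above. Both hold for arbitrary real $(1,1)$-classes.

\begin{thm}\label{holo}
Let $\theta$ be a closed real analytic semipositive $(1,1)$-form of maximal rank $q$ on $X$, with $0<q<n$. If its null foliation is not holomorphic, then there is a coherent subsheaf $\cN\subset\Omega^1_X$ with
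\[ c_1(\cN)\cdot\theta^q\cdot\omega^{n-q-1}>0. \]
\end{thm}

\begin{thm}\label{closed}
Let $\theta$ be a closed real analytic semipositive $(1,1)$-form on $X$ with holomorphic null foliation. If every finite dimensional linear representation of $\pi_1(X)$ has finite image, then the null foliation is induced by a meromorphic map $X\dashrightarrow Y$.
\end{thm}

\noindent The second statement leads to a criterion that involves no assumption on $K_X$.

\begin{thm}\label{criterion}
Suppose that every finite dimensional linear representation of $\pi_1(X)$ has finite image. For a line bundle $L$ with a real analytic metric of semipositive curvature the following are equivalent:
\begin{itemize}
\item[(i)] $L$ is abundant;
\item[(ii)] $\kappa(L)\geq\max\{0,\nu(L)-1\}$;
\item[(iii)] the null foliation is holomorphic.
\end{itemize}
In this case the null foliation is the Kodaira--Iitaka fibration of $L$.
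\end{thm}

\noindent Besides \cite{Bru10}, the closest earlier results are the following. Null foliations are known to be holomorphic when the leaves are parabolic \cite{KP13}, and on a suitable open set when $q=1$ and the class contains several smooth semipositive forms \cite{Koi21}. Wu and Zheng \cite{WZ02} proved that the leaves are closed for the Ricci form of a real analytic metric of nonpositive bisectional curvature. The model for Theorem~\ref{closed} is the theory of Riemannian foliations of Molino \cite{Mol88} and Ghys \cite{Ghy84}: on a simply connected manifold, leaf closures are orbits of commuting transverse Killing fields. That theory does not apply here, because our foliation is singular and its transverse metric degenerates. Nor does it show that the leaves are closed. We replace completeness by Key Lemma~\ref{key}, and we close the leaves by Hodge theory.

\section{Null Foliations}

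\noindent Until Section~\ref{iitaka-sec} we assume $0<q<n$, and we put
\[ k=n-q,\qquad \Gamma=\theta^q\wedge\omega^{k-1}. \]
The complement of $X^\circ$ has measure zero. For a real $(1,1)$-form $\beta$ on $X^\circ$, the form $\beta\wedge\Gamma$ is the $\omega$-trace of $\beta|_\cF$ times a positive volume form. On $X^\circ$ the bundle $N=T_X/\cF$ carries the metric $\theta$. Along a leaf it is the holomorphic normal bundle.

Locally $\theta=\ddb\varphi$ with $\varphi$ real analytic. Following Calabi \cite{Cal53} we use the \textit{polarization} of $\varphi$, that is, the holomorphic function $\varphi(z,\zeta)$ with $\varphi(z,\bar z)=\varphi(z)$. For $B\subset\C^n$ write $B^*=\{\bar z:z\in B\}$. A coordinate ball $B$ is called \textit{small} if $\varphi(z,\zeta)$ is holomorphic on $B\times B^*$. For $z\in B$ consider
\[ p_z:B^*\to T^*_{X,z},\qquad p_z(\zeta)=\partial_z\varphi(z,\zeta). \]
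Let $\cN_z\subset T^*_{X,z}$ be the span of all derivatives of $p_z$ of positive order at $\bar z$. For $z\in X^\circ$ the first derivatives span $N_z^*$.

A vector $\xi\in T_{X,z}$ annihilates $\cN_z$ exactly when $\zeta\mapsto\xi\varphi(z,\zeta)$ is constant. Hence $\cN_z$ does not depend on the coordinates or the potential. Moreover, for every nonempty open $O\subset B^*$,
\begin{equation}\label{span}
\cN_z=\operatorname{span}\{d_z(\varphi(z,\zeta)-\varphi(z,\zeta')) : \zeta,\zeta'\in O\}.
\end{equation}
The forms on the right are holomorphic in $z$. So $\dim\cN_z$ takes its maximal value $r\geq q$ exactly outside a proper analytic subset $S\subset X$. On $X\setminus S$ the $\cN_z$ form a holomorphic subbundle, which extends to a saturated coherent subsheaf $\cN\subset\Omega^1_X$. Locally this extension is the saturation of the span of $r$ suitable forms in \eqref{span}.

\begin{lem}\label{rq}
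The null foliation is holomorphic if and only if $r=q$. In this case it extends to the singular holomorphic foliation $\cN^\perp$ on $X$, which is regular on $X\setminus S\supset X^\circ$.
\end{lem}
\begin{proof}
If $r=q$, then $\cN=N^*$ on $X^\circ$. Conversely, let $\xi$ be a local holomorphic section of $\ker\theta$. Polarizing $\bar\partial(\xi\varphi)=0$ shows that $\xi\varphi(z,\zeta)$ is independent of $\zeta$. Thus $\xi$ annihilates $\cN$.
\end{proof}

\noindent The next computation goes back to Bedford and Burns \cite{BB79}; see also \cite{KP13}.

\begin{lem}\label{curv}
Along each leaf, $(N,\theta)$ is Griffiths seminegative. In particular the leafwise curvature form $\sigma$ of $\det N^*$ is semipositive. If $\sigma=0$ on $X^\circ$, then $\cF$ is holomorphic.
\end{lem}
\begin{proof}
Choose coordinates in which the leaf is $\{x_1=\dots=x_q=0\}$. Let $\partial_t$ be a constant vector field tangent to it, and put $H_{a\bar b}=\varphi_{x_a\bar x_b}$. Since $\theta$ has rank $q$,
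\[ \varphi_{t\bar t}=\sum\varphi_{t\bar x_b}H^{\bar ba}\varphi_{x_a\bar t}. \]
The two outer factors vanish on the leaf. Applying $\partial_{x_c}\partial_{\bar x_d}$ we obtain, on the leaf,
\[ \partial_t\partial_{\bar t}H_{c\bar d}-\sum\partial_tH_{c\bar b}\,H^{\bar ba}\,\partial_{\bar t}H_{a\bar d}
=\sum\varphi_{t\bar x_b\bar x_d}H^{\bar ba}\varphi_{x_ax_c\bar t}. \]
The left side is minus the curvature of $N$ in the direction $\partial_t$. The right side is a semipositive matrix, and it vanishes only if all $\varphi_{t\bar x_b\bar x_d}$ vanish.

The kernel of $\theta$ is spanned by the fields $\partial_t-\sum\varphi_{t\bar x_b}H^{\bar ba}\partial_{x_a}$. If all $\varphi_{t\bar x_b\bar x_d}$ vanish on the leaf, so does $\bar\partial$ of these fields. Hence $\sigma=0$ implies that $\ker\theta$ is stable under $\bar\partial$ at every point of $X^\circ$.
\end{proof}

\begin{lem}\label{sections}
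Let $\theta$ be the curvature of a metric on $L$. Then all sections of multiples of $L$ are parallel along the leaves, and $\kappa(L)\leq q$. If $\kappa(L)\geq q-1$, then $\cF$ is holomorphic.
\end{lem}
\begin{proof}
For $e\in H^0(X,mL)$ we have $\ddb|e|^2=i\langle De,De\rangle-m|e|^2\theta$. Integrating against $\Gamma$ and using $\theta^{q+1}=0$ gives $De|_\cF=0$. So ratios of sections are constant on the leaves, and $\kappa(L)\leq q$. For $e\neq0$ the function $u=\log|e|^2$ is also constant on the leaves.

If $\kappa(L)\geq q-1$, choose such an $e$, and ratios $\phi_1,\dots,\phi_{q-1}$ with generically independent differentials. Since $\ddb u=-m\theta$ has rank $q$, the function $u$ is not locally a function of the $\phi_j$. Hence $d\phi_1,\dots,d\phi_{q-1},\partial u$ is a frame of $N^*$ on some open set. The antiholomorphic derivatives of $\partial u$ are contractions of $\theta$, so they lie in $N^*$. Thus $N^*$ is holomorphic there.
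\end{proof}

\section{The Degree Inequality}

\noindent By Lemma~\ref{curv}, Theorem~\ref{holo} follows from

\begin{thm}\label{degree}
We have $\displaystyle\int_{X^\circ}\sigma\wedge\Gamma\leq2\pi\,c_1(\cN)\cdot\Gamma$.
\end{thm}
\begin{proof}
The idea is to compare $\det\cN$ with $\det N^*$ by means of a Wronskian of $p_z$. The filtration used for this is the analogue of Freeman's filtration in CR geometry.

\textit{Step 1: the Wronskian.} Let $E_j(z,\zeta)$ be the span of the derivatives of $p_z$ of orders $1,\dots,j$ at $\zeta$, and let $r_j$ be the generic value of $\dim E_j/E_{j-1}$. Then $r_1=q$ and $\sum r_j=r$. Put $m=\sum jr_j$.

An element of $\Sym^j\overline{T}_X$ acts on $p_z$ as a differential operator in $\zeta$ with constant coefficients. Choose $r_j$ such operators for every $j$, apply them to $p_z$, and take the wedge product of the resulting $r$ covectors. This defines a linear map
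\[ W(z,\zeta):\bigotimes_j\Lambda^{r_j}\Sym^j\overline{T}_X\longrightarrow\Lambda^rT^*_X, \]
which is holomorphic on $B\times B^*$ and not identically zero.

A change of the coordinates $\zeta$ alters a derivative of order $j$ by an element of $E_{j-1}$. At a general point the factors of order less than $j$ either span $E_{j-1}$ or have zero wedge product. So $W$ is a tensor. Its values are multiples of a local generator of $\det\cN\subset\Omega^r_X$, and this generator vanishes only in codimension two. Therefore $W(z,\bar z)$ is a nonzero real analytic section of $\det\cN\otimes(\overline{T}{}^*_X)^{\otimes m}$ on all of $X$.

\textit{Step 2: restriction to a leaf.} Let $z_0\in X^\circ$. For $(z,\zeta)$ near $(z_0,\bar z_0)$ the map $p_z$ has constant rank $q$. Compute $W$ in coordinates in which $p_z$ depends on only $q$ variables. We see that $W$ descends to a tensor $W_0(z,\zeta)$ on $\overline{T}_X/\ker dp_z\cong E_1(z,\zeta)$, and that for fixed $z$ this tensor depends only on $p_z(\zeta)$. For $\zeta=\bar z$ the isomorphism just used is the isometry $\overline N\cong N^*$ given by $\theta$.

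Let $z,z'$ vary in the leaf through $z_0$. The function $p_z(\overline{z'})$ is holomorphic in $(z,\overline{z'})$. Its derivative in $\overline{z'}$ vanishes for $z=z'$, hence identically. So $p_z(\bar z)=p_z(\bar z_0)$, and $W_0(z,\bar z)=W_0(z,\bar z_0)$. Thus, along each leaf, $W_0$ is a holomorphic section of
\[ \det\cN\otimes\det N\otimes\bigotimes_{j\geq2}\Lambda^{r_j}\Sym^jN. \]
Fix a smooth metric on $\det\cN$, with curvature $\Theta\in2\pi c_1(\cN)$. The factors with $j\geq2$ are Griffiths seminegative by Lemma~\ref{curv}. Hence, where $W_0\neq0$,
\begin{equation}\label{PL}
\ddb\log|W_0|^2\wedge\Gamma\geq(\sigma-\Theta)\wedge\Gamma.
\end{equation}

\textit{Step 3: integration.} Define $g\geq0$ by $\theta^q\wedge\omega^k=g\,\omega^n$. Then $|\Gamma|\leq Cg$. Also $|dg|^2\leq Cg$, since $g$ is smooth and nonnegative. So the forms $\ddb\log(g+\epsilon)\wedge\Gamma$ are bounded uniformly in $\epsilon$. By Stokes' theorem and dominated convergence,
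\begin{equation}\label{logg}
\int_{X^\circ}\ddb\log g\wedge\Gamma=0,
\end{equation}
and the integrand is bounded.

The smooth Hermitian form
\[ \alpha\mapsto q\,i\alpha\wedge\bar\alpha\wedge\theta^{q-1}\wedge\omega^k/\omega^n \]
on $T_X^*$ restricts to $g|\alpha|^2_\theta$ on $N^*$. Measuring $W$ with this form, we see that $G=g^m|W_0|^2$ extends smoothly to $X$. It is positive almost everywhere. On $\{G>0\}$ we have
\[ \ddb\log(G+\epsilon)\geq\frac{G}{G+\epsilon}\,\ddb\log G, \]
and $\ddb\log G\wedge\Gamma$ is bounded below by \eqref{PL}. Stokes' theorem and Fatou's lemma give $\int_{G>0}\ddb\log G\wedge\Gamma\leq0$. Together with \eqref{PL} and \eqref{logg} this proves the theorem.
\end{proof}

\begin{prop}\label{adjoint}
The null foliation is holomorphic in each of the following cases:
\begin{itemize}
\item[(i)] $a[\theta]-c_1(K_X)$ is nef for some $a\geq0$;
\item[(ii)] $X$ is projective, $\theta$ is the curvature of a metric on $L$, and $aL-(K_X+\Delta)$ is nef for some $a\geq0$ and some log canonical pair $(X,\Delta)$.
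\end{itemize}
\end{prop}
\begin{proof}
Since $[\theta]$ is nef, we may take $a$ to be a positive integer. It suffices to show $c_1(\cN)\cdot\Gamma\leq0$ for one K\"ahler form $\omega$.

(i) We use Enoki's argument \cite{Eno88}. For $\epsilon>0$ choose a K\"ahler form $\beta$ in $2\pi([a\theta+\epsilon\omega]-c_1(K_X))$. By the Aubin--Yau theorem there is a K\"ahler form $\omega_\epsilon\in2\pi[a\theta+\epsilon\omega]$ with $\operatorname{Ric}\omega_\epsilon=-\omega_\epsilon+\beta$. The mean curvature of $\Omega^1_X$ for this metric is at most the identity. Curvature decreases in subsheaves, so
\[ 2\pi\,c_1(\cN)\cdot\omega_\epsilon^{n-1}\leq\frac rn\int_X\omega_\epsilon^n=O(\epsilon^k). \]
The left side equals $c\,\epsilon^{k-1}c_1(\cN)\cdot\Gamma+O(\epsilon^k)$ with $c>0$. Now let $\epsilon\to0$.

(ii) Take $\omega\in c_1(A)$ with $A$ ample, so that $[\Gamma]$ is a movable curve class. For rational $\epsilon>0$ choose an effective $H\sim_\Q aL-K_X-\Delta+\epsilon A$ such that $(X,\Delta+H)$ is log canonical. On a log resolution take as boundary the strict transform of $\Delta+H$ plus the reduced exceptional divisor. The log canonical class of this pair is pseudo-effective.

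For such a pair, every quotient of the orbifold cotangent bundle has nonnegative degree on movable classes \cite[Thm.~1.3]{CP19}. This bundle lives on an adapted cover. It contains the pull back of the ordinary cotangent bundle, and its determinant is the pull back of the log canonical class. Apply the theorem to the quotient by the subsheaf induced by $\cN$ and to the pull back of $[\Gamma]$. Exceptional divisors have degree zero on this class, so
\[ c_1(\cN)\cdot\Gamma\leq(K_X+\Delta+H)\cdot\Gamma=\epsilon A\cdot\Gamma. \]
Again let $\epsilon\to0$.
\end{proof}

\section{Transverse Killing Fields}\label{killing-sec}

\noindent In this section and the next we assume that $\cF$ is holomorphic. We regard it as a regular foliation on $X\setminus S$, with normal bundle $N$ dual to $\cN$. An object is \textit{basic} if it is locally pulled back from the space of plaques. The form $\theta$ is basic, and on $X^\circ$ it is a transverse K\"ahler metric.

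\begin{Def}
A \textbf{Killing potential} on an open set $U\subset X$ is a real valued real analytic function $f$ which is basic on $U\cap X^\circ$ and whose transverse gradient $v$, defined by $f_{\bar l}=\sum v^j\varphi_{j\bar l}$, is a holomorphic section of $N$ on $U\cap X^\circ$.
\end{Def}

\noindent As usual in K\"ahler geometry, $i(v-\bar v)$ is then a transverse Killing field preserving the complex structure, and locally every such field arises in this way. In particular the germs of Killing potentials at a point of $X^\circ$ form a finite dimensional space. The next statement extends Nomizu's continuation theorem \cite{Nom60} across the degeneracy locus.

\begin{prop}\label{continuation}
Killing potentials form a local system on $X$. Their gradients are holomorphic outside $S$ and meromorphic along $S$.
\end{prop}
\begin{proof}
Let $B$ be a small ball, and let $f$ be a Killing potential on a sufficiently small ball $U\subset B\cap X^\circ$. We must extend $f$ to $B$. Lift $v$ to a holomorphic vector field on $U$. Then $f=v\varphi-h$ with $h$ holomorphic. Since $f$ is real, on $U\times U^*$ we have
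\[ f(z,\zeta)=v(z)\cdot\partial_z\varphi(z,\zeta)-h(z)
=\overline{v(\bar\zeta)}\cdot\partial_\zeta\varphi(z,\zeta)-\overline{h(\bar\zeta)}. \]
The second expression extends $f$ holomorphically to $B\times U^*$. The first gives
\begin{equation}\label{vf}
v(z)\cdot\partial_z\bigl(\varphi(z,\zeta)-\varphi(z,\zeta')\bigr)=f(z,\zeta)-f(z,\zeta').
\end{equation}
Let $\zeta,\zeta'$ range over $U^*$. By \eqref{span} and Cramer's rule, \eqref{vf} extends $v$ to a meromorphic section of the dual of $\cN$ on $B$, holomorphic outside $S$.

Now fix $\zeta'\in U^*$ and read \eqref{vf} as a formula for $f(z,\zeta)$. It extends $f$ to $(B\setminus S)\times B^*$. By symmetry $f$ also extends to $B\times(B\setminus S)^*$. The two extensions agree on their connected common domain. The remaining set $S\times S^*$ has codimension at least two, so $f$ extends to $B\times B^*$. The defining identities persist by analytic continuation.
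\end{proof}

\noindent We denote the monodromy representation of this local system by $\rho$. \textit{For the rest of this section assume that $\rho$ is trivial.} Then every local Killing potential is the restriction of an element of the space $\fp$ of global ones.

Let $\fz$ be the real vector space of those gradients $v$ of elements of $\fp$ which satisfy $(v-\bar v)f=0$ for all $f\in\fp$. Choose a basis $v_1,\dots,v_s$ of $\fz$, with potentials $f_1,\dots,f_s$. The case $s=0$ is allowed. The field $i(v_j-\bar v_j)$ preserves $\theta$ and every $f\in\fp$. Hence $v_j$ commutes with the gradient of every $f\in\fp$.

The Gram matrix $\langle v_j,v_l\rangle_\theta=v_jf_l$ is real. Suppose that one of the $v_j$ is a combination of generically independent ones. The coefficients are then both holomorphic and real, hence constant, which is impossible for a basis. So the $v_j$ are linearly independent over $\C$ on a dense Zariski open set $X'\subset X\setminus S$. Together with $\cF$ they span a regular holomorphic foliation $\cG$ of rank $k+s$ on $X'$.

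Around each point of $X'$ choose transverse coordinates $(w,b)\in\C^s\times\C^{q-s}$ for $\cF$, ranging over a polydisc centered at $0$, such that $v_j=\partial/\partial w_j$. If $\varphi$ is a basic potential, the holomorphic functions $h_j=v_j\varphi-f_j$ satisfy $v_lh_j=v_jh_l$. So $h_j=v_jh$ for a holomorphic $h$. The potential $\Phi=\varphi-h-\bar h$ has $v_j\Phi=f_j$, which is real. Thus
\[ \Phi=\Phi(y,b),\quad y=\re w,\qquad \nabla_y\Phi=\mu:=2(f_1,\dots,f_s). \]
We call $(w,b,\Phi)$ an \textit{adapted chart}. The plaques of $\cG$ are the fibers of $b$. We record two consequences of the commutation relations:
\begin{itemize}
\item[(A)] Two adapted charts are locally related by $w'=w+a(b)$, $b'=b'(b)$, and their potentials differ by a pluriharmonic function of $b$.
\item[(B)] Every $f\in\fp$ has the form $v\Phi-h$, where $h$ and the coefficients of $v$ are holomorphic functions of $b$ alone.
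\end{itemize}

\noindent The following is a standard argument from the theory of rigid geometric structures \cite{Gro88}. Call two points of a transversal $\tau\subset X^\circ$ to $\cF$ \textit{equivalent} if some germ of holomorphic isometry sends one to the other and preserves every $f\in\fp$.

\begin{lem}\label{rigid}
Let $\tau\subset X'\cap X^\circ$ be the transversal of an adapted chart. On the intersection of an equivalence class with a compact subset of $\tau$, the map $b$ takes finitely many values.
\end{lem}
\begin{proof}
A unitary frame $e$ on $\tau$ determines Riemannian normal coordinates. The Taylor coefficients in these coordinates of the metric, the complex structure and the functions $f\in\fp$ are real analytic functions of $e$. Let $\Sigma$ be a common level set of all these functions. It is a closed real analytic subset of the frame bundle.

By analyticity, two frames $e,e'$ lie in the same level set exactly when $\exp_{e'}\circ\exp_e^{-1}$ is a holomorphic isometry preserving $\fp$ pointwise. So $\Sigma$ projects onto an equivalence class. Moreover $\Sigma$ is locally homogeneous, hence a submanifold.

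Differentiate $\exp_{e_t}\circ\exp_{e_0}^{-1}$ along a curve $e_t$ in $\Sigma$. We get a Killing field that preserves the complex structure and annihilates $\fp$. It equals $i(v-\bar v)$ for some $v\in\fz$, so it annihilates $b$. Thus $b$ is locally constant on $\Sigma$. The frame bundle is proper over $\tau$, and the lemma follows.
\end{proof}

\noindent The flows of the $v_j$ are only defined transversally, and their lifts may run into $S$ in finite time. Nevertheless their action on $\theta$ can be continued for all time.

\begin{thm}[Key Lemma]\label{key}
There is a real analytic function $K$ on $X\times\R^s$ with the following properties:
\begin{itemize}
\item[(i)] if $x$ has coordinates $(w,b)$ in an adapted chart and $y$ is small, then
\[ K(x,y)=\Phi(\re w+y,b)-\Phi(\re w,b); \]
\item[(ii)] $\theta+\ddb K(\cdot,y)\geq0$ for every $y\in\R^s$.
\end{itemize}
\end{thm}
\begin{proof}
\textit{Step 1: small $y$.} Let $\alpha\neq0$ be a multi-index, choose $j$ with $\alpha_j>0$, and let $\alpha'$ be obtained by lowering $\alpha_j$ by one. The real function
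\[ c_\alpha=v^\alpha\Phi=v^{\alpha'}f_j=\bar v^{\alpha'}f_j \]
is defined on all of $X'$. On a small ball, the second expression polarizes holomorphically to $(B\setminus S)\times B^*$, and the third to $B\times(B\setminus S)^*$. As in Proposition~\ref{continuation}, $c_\alpha$ extends to $B\times B^*$.

Cauchy's estimates along the commuting local flows of the $v_j$ give $|c_\alpha|\leq C^{|\alpha|}\alpha!$ locally uniformly on $(B\setminus S)\times B^*$. The same holds on $B\times B^*$, by the maximum principle on discs whose boundaries avoid $S$. Since $X$ is compact, there is $\delta>0$ such that
\begin{equation}\label{coeff}
2^{|\alpha|}|c_\alpha|/\alpha!\leq(2\delta)^{-|\alpha|}
\end{equation}
on a neighborhood of $X$ in its complexification. So $K=\sum_{\alpha\neq0}c_\alpha(2y)^\alpha/\alpha!$ is real analytic on $X\times(-\delta,\delta)^s$ and satisfies (i).

\textit{Step 2: almost all trajectories are complete.} Suppose that $K$ has been continued to $X\times Q$, where $Q=(-R,R)^s$. Fix $y\in Q$. For $|t|\leq1$ put
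\[ K_t=K(\cdot,ty),\qquad\theta_t=\theta+\ddb K_t,\qquad m_t=\theta_t^q\wedge\omega^k. \]
Let $\xi$ be the real vector field on $X'$ which is orthogonal to $\cF$ for $\omega$ and projects to $\sum y_j(v_j+\bar v_j)$. On $X'$ the forms $\theta_t$ are basic, and
\begin{equation}\label{transport}
\iota_\xi\theta_t=\tfrac i2(\bar\partial-\partial)\dot K_t,\qquad
\xi\,\partial^\alpha K=\sum_jy_j\,\partial_j\partial^\alpha K\quad(\alpha\neq0).
\end{equation}
Here $\partial_j$ and $\partial^\alpha$ are derivatives in the second argument of $K$. These assertions follow from (i) for small values of the second argument, and then for all values by analytic continuation.

The first identity gives $\mathcal L_\xi\theta_t=\dot\theta_t$. The form $\iota_\xi\omega$ vanishes on $\cF$, so $\theta_t^q\wedge\iota_\xi\omega=0$. Therefore
\[ \iota_\xi m_t=q\,\iota_\xi\theta_t\wedge\theta_t^{q-1}\wedge\omega^k. \]
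By \eqref{transport} this form extends smoothly to $X$, and $\mathcal L_\xi m_t=\dot m_t$. Let $\psi_t$ be the flow of $\xi$, and let $X_t\subset X'$ be its domain at time $t$. Then $\psi_t^*m_{-t}=m_0$ on $X_t$.

We now argue as in Aizenman's avoidance criterion \cite{Aiz78}. Choose a quasi-plurisubharmonic function $\lambda$ on $X$ which is smooth on $X'$ and tends to $-\infty$ along $X\setminus X'$. Its differential is integrable. Hence
\[ \int_0^1\!\!\int_{X_t}|\xi\lambda|\circ\psi_t\;m_0\,dt\leq\int_0^1\!\!\int_{X'}|d\lambda\wedge\iota_\xi m_{-t}|\,dt<\infty. \]
So for almost every $x$, the function $\lambda$ stays bounded along the part of the trajectory of $x$ with $0\leq t\leq1$. This part remains in a compact subset of $X'$, and thus $x\in X_1$. In particular $X_1$ is dense in $X$.

On $X_1$, \eqref{transport} gives $\theta_1=\psi_1^*\theta$ and $\partial^\alpha K(x,y)=\partial^\alpha K(\psi_1x,0)$ for $\alpha\neq0$. By continuity and \eqref{coeff}, on all of $X$ we have $\theta_1\geq0$ and
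\begin{equation}\label{uniform}
|\partial^\alpha K(\cdot,y)|/\alpha!\leq(2\delta)^{-|\alpha|}\qquad(\alpha\neq0).
\end{equation}

\textit{Step 3: continuation.} Since $K$ is real analytic near $X\times\{y\}$, the functions $\partial^\alpha K(\cdot,y)/\alpha!$ are bounded by $C_y^{|\alpha|}$ on some neighborhood of $X$ in its complexification. At real points they satisfy \eqref{uniform}. Apply the two constants theorem in one variable at a time. It shows that they are bounded by $\delta^{-|\alpha|}$ on a smaller neighborhood, which does not depend on $\alpha$.

Thus $K$ continues to $X\times(y+(-\delta,\delta)^s)$ for every $y\in Q$. These continuations are compatible, because $Q$ and the cubes are convex. So $R$ can be replaced by $R+\delta$. Iterating gives $K$ on $X\times\R^s$, and Step 2 gives (ii).
\end{proof}

\noindent Consider an adapted chart in which $b$ ranges over $D$, and choose a holomorphic section $b\mapsto x_b$ with $w=0$. The formula
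\[ \Phi(y,b)=\Phi(0,b)+K(x_b,y) \]
continues $\Phi$ to $\R^s\times D$. Identity (i) now holds for all $y$. By (ii), $\Phi(\re w,b)$ is plurisubharmonic on $\C^s\times D$. By (B), all $f\in\fp$ continue to $\C^s\times D$ as well. Finally, by analytic continuation, the coordinate changes (A) respect the continued form $\ddb\Phi$ and the continued functions $f$, for all $w\in\C^s$.

\section{Closed Leaves}

\noindent We first show that the larger foliation $\cG$ has leaves with analytic closure. Let $\eta_j$ be the holomorphic $1$-forms along $\cG$ given by $dw_j$ in adapted charts. They are dual to the $v_j$, and their common kernel is $\cF$.

\begin{prop}\label{Gleaves}
Assume that $\rho$ is trivial.
\begin{itemize}
\item[(i)] Let $M$ be a leaf of $\cG$ meeting $X^\circ$. There are a pluriharmonic map $y:M\to\R^s$ with $2\partial y_j=\eta_j$ and a strictly convex real analytic function $\Phi_M$ on $\R^s$ such that $\mu=\nabla\Phi_M(y)$ on $M$.
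\item[(ii)] For all $x$ in a set of positive measure, the leaf of $\cG$ through $x$ is closed in $X'$, and its closure in $X$ is analytic of dimension $k+s$.
\end{itemize}
\end{prop}
\begin{proof}
(i) Take an adapted chart centered at a point of $M\cap X^\circ$, and put $\Phi_M=\Phi(\cdot,0)$. This function is convex, and its Hessian at $0$ is positive definite. If it were affine on a segment, it would be affine on a line by analyticity, and on all parallel lines by convexity. So it is strictly convex, and $\nabla\Phi_M$ is injective.

Continue $w$ to the universal cover of $M$. The identity $\mu=\nabla\Phi_M(\re w)$ persists. Since $\mu$ is single valued on $M$, so is $y=\re w$.

(ii) If $s=q$ there is nothing to prove. Otherwise we construct a transverse invariant measure for $\cG$ of finite total mass, by K\"ahler reduction. Fix $x_0\in X'\cap X^\circ$, put $c=\mu(x_0)$, and define
\[ u(x)=\inf_{y\in\R^s}\bigl(K(x,y)-\langle c,y\rangle\bigr)\leq0. \]
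By convexity $u(x_0)=0$. In any adapted chart,
\[ \Phi+u=\langle c,\re w\rangle+\Psi(b),\qquad\Psi(b)=\inf_y\bigl(\Phi(y,b)-\langle c,y\rangle\bigr). \]
Kiselman's minimum principle \cite{Kis78} says that the infimum over $w$ of a plurisubharmonic function on $\C^s\times D$ independent of $\im w$ is plurisubharmonic or identically $-\infty$. As $X'$ is connected, $u$ is $\theta$-plurisubharmonic on $X'$. Being bounded above, it extends to $X$. We get a closed positive current $T=\theta+\ddb u$ on $X$, which is basic for $\cG$ on $X'$.

Now use an adapted chart centered at $x_0$ and contained in $X^\circ$. For $b$ in a small ball $D$ about $0$, the infimum defining $\Psi(b)$ is attained at the unique solution $y(b)$ of $\nabla_y\Phi=c$. This solution is close to $0$ and depends analytically on $b$. The complex Hessian of $\Psi$ is a Schur complement of that of $\Phi$, so it is positive definite on $D$. Let $\Omega$ be the union of the leaves of $\cG$ through the plaques over $D$. It is open, and $T$ is smooth on it. Non-pluripolar products on a compact K\"ahler manifold have finite mass \cite[Prop.~1.6]{BEGZ10}. Hence
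\begin{equation}\label{mass}
\int_\Omega T^{q-s}\wedge\omega^{k+s}<\infty.
\end{equation}

We claim that each leaf contains only finitely many plaques over $D$. Suppose that $b,b'\in D$ lie on the same leaf. Compose the continued coordinate changes (A) along a path joining them. The composite maps a neighborhood of $\C^s\times\{b\}$ to one of $\C^s\times\{b'\}$, preserving $\ddb\Phi$ and all $f\in\fp$. In particular it preserves $\mu$. After a translation in $\im w$ it therefore sends $(y(b),b)$ to $(y(b'),b')$. So these two points are equivalent, and Lemma~\ref{rigid} proves the claim.

Cover $\Omega$ by countably many foliation boxes whose spaces of plaques embed into $D$ by holonomy, and replace the boxes by disjoint Borel subsets. This gives a Borel map $p:\Omega\to D$ such that $x$ and $p(x)$ lie on the same leaf. By Fubini's theorem, the integral \eqref{mass} equals
\[ \int_D\Bigl(\int_{p^{-1}(b)}\omega^{k+s}\Bigr)(\ddb\Psi)^{q-s}. \]
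Thus $p^{-1}(b)$ has finite volume for almost all $b$. The saturation of a null subset of $D$ is a null set, and every leaf in $\Omega$ is a finite union of fibers of $p$. Hence the leaf through almost every point of $\Omega$ has finite volume.

Such a leaf has only finitely many plaques in each relatively compact foliation box. So it is a closed analytic subset of $X'$ of finite volume. By Bishop's theorem \cite{Bis64} its closure in $X$ is analytic.
\end{proof}

\noindent To pass from $\cG$ to $\cF$ we need two standard facts. For algebraic foliations the first is due to Bonnet \cite{Bon06}.

\begin{lem}\label{hull}
There is a dominant meromorphic map $\pi:X\dashrightarrow Y$ with irreducible general fiber such that the leaf of $\cF$ through a very general point is Zariski dense in the fiber through that point.
\end{lem}
\begin{proof}
The Zariski closure of a leaf is irreducible and invariant under $\cF$. The cycle space of $X$ has countably many irreducible components, and they are compact \cite{Fuj78}. In an irreducible compact family, invariance either holds for the general member or holds only over a proper analytic subset of the base. By induction on the dimension of the base, the invariant irreducible subvarieties not contained in $S$ form countably many irreducible families, each parametrized by a Zariski open subset of a compact subvariety of the cycle space.

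Among the families whose members cover a dense subset of $X$, choose one with members of minimal dimension $d$. For very general $x$, the Zariski closure of the leaf through $x$ has dimension at least $d$. It is contained in every member of the chosen family through $x$. So there is exactly one such member, and it equals this closure. The family therefore defines the map $\pi$.
\end{proof}

\noindent By flattening and resolution we choose a holomorphic model $\pi:\widehat X\to Y$ with connected fibers, where $\widehat X\to X$ is a modification and $\widehat X$, $Y$ are compact K\"ahler manifolds. We may arrange that every divisor of $\widehat X$ whose image in $Y$ has codimension at least two is contracted in $X$. Let $Y^\circ$ be a dense Zariski open set over which $\pi$ is smooth.

\begin{lem}\label{invariants}
If $b_1(X)=0$ and $V$ is a fiber over $Y^\circ$, then $H^1(V,\R)$ contains no nonzero class invariant under $\pi_1(Y^\circ)$.
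\end{lem}
\begin{proof}
The Leray spectral sequence of a smooth proper map with K\"ahler total space degenerates \cite{Del68}. So an invariant class extends to $U=\pi^{-1}(Y^\circ)$. Since $b_1(\widehat X)=0$, a class in $H^1(U,\R)$ is determined by its residues $a_i$ along the divisorial components $D_i$ of $\widehat X\setminus U$. These satisfy $\sum a_i[D_i]=0$ in $H^2(\widehat X,\R)$. By the $\partial\bar\partial$-lemma the class is therefore represented by $d^cu$, with $u$ pluriharmonic on $U$. Such a function is constant on the compact fiber $V$.
\end{proof}

\begin{thm}\label{closed2}
If $\rho$ is trivial and $b_1(X)=0$, then $\cF$ is induced by $\pi$.
\end{thm}
\begin{proof}
Suppose that the general fibers of $\pi$ have dimension $k+l$ with $l>0$. By Proposition~\ref{Gleaves}(ii) they are tangent to $\cG$ on a set of positive measure, hence everywhere.

Choose a dense Zariski open set $\widehat X'\subset\widehat X$ which maps isomorphically into $X'$. After blowing up and shrinking $Y^\circ$, we may assume that its complement is a relative normal crossing divisor over $Y^\circ$. Take a fiber $V$ over $Y^\circ$ which contains a Zariski dense leaf and for which $V'=V\cap\widehat X'$ meets $X^\circ$. Every meromorphic function on $V$ which is constant along $\cF$ is then constant. We will construct a nonconstant one.

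The connected manifold $V'$ lies in a leaf $M$ of $\cG$. The $\eta_j$ restrict to closed holomorphic forms on $V'$ with common kernel $\cF$. They are meromorphic on $V$, because the $v_j$ are meromorphic on $X$. Let $P=\bigcup P_i$ be the union of their polar divisors. The map $y$ of Proposition~\ref{Gleaves}(i) extends pluriharmonically to $V\setminus P$. The map $\mu=\nabla\Phi_M(y)$ is continuous on all of $V$.

\textit{Step 1: $y$ is proper and has logarithmic singularities.} The map $\nabla\Phi_M$ is a homeomorphism onto an open subset of $\R^s$. Suppose that $y$ is bounded along a sequence tending to $x\in P$. Then $\mu(x)$ lies in that open subset, so $y$ is bounded near $x$. It would then extend pluriharmonically across $x$, which is impossible. Hence $|y|\to\infty$ along $P$.

By strict convexity there is $c>0$ with
\[ \langle\nabla\Phi_M(y)-\nabla\Phi_M(0),y\rangle\geq c|y|\qquad\text{for }|y|\geq1. \]
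For $x\in P$ put $e=\mu(x)-\nabla\Phi_M(0)$. By continuity of $\mu$ we have $|y|\leq C\langle e,y\rangle$ near $x$. So the pluriharmonic functions $-C\langle e,y\rangle$ and $y_j-C\langle e,y\rangle$ are bounded above, and they extend plurisubharmonically across $P$. By the support theorem for closed currents, $\ddb y_j$ is a real linear combination of the currents $[P_i]$.

\textit{Step 2: a form with integral residues.} Since $l>0$, some $y_j$ is nonconstant. Hence the classes $[P_i]$ are linearly dependent in $H^2(V,\R)$. They are rational classes, so $\sum n_i[P_i]=0$ for some integers $n_i$, not all zero. By the $\partial\bar\partial$-lemma there is a pluriharmonic function $u$ on $V\setminus P$ such that $\gamma=2\partial u$ is a closed logarithmic form with residues $n_i$.

Number the forms so that $\eta_1,\dots,\eta_l$ are generically independent on $V$. For $0\leq\chi\in C_c^\infty(\R^s)$ put
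\[ \beta=\chi(y)\bigwedge_{j\leq l}i\eta_j\wedge\bar\eta_j. \]
This form is closed, because $d(\chi(y))$ vanishes on $\cF$. By Step 1 it has compact support in $V\setminus P$. Stokes' theorem gives
\[ \int_Vi\partial u\wedge\bar\partial u\wedge\beta\wedge\omega^{k-1}=0. \]
As $\chi$ is arbitrary, $\gamma$ vanishes on $\cF$. So $\gamma=\sum_{j\leq l}a_j\eta_j$ with meromorphic functions $a_j$. Contracting $0=d\gamma=\sum da_j\wedge\eta_j$ with vectors in $\cF$ shows that the $a_j$ are constant along $\cF$. Therefore they are constants.

\textit{Step 3: its periods are rational.} Let $I\subset H^1(V',\Q)$ be the subspace invariant under $\pi_1(Y^\circ)$. The forms $\eta_j$ are defined on all fibers of $\widehat X'\to Y^\circ$, and their periods vary holomorphically with the fiber. By Proposition~\ref{Gleaves}(i) these periods are purely imaginary for a dense set of fibers. So they are locally constant, and $[\eta_j]\in I\otimes\C$. By Step 2, also $[\gamma]\in I\otimes\C$.

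The residue map along the components of $V\setminus V'$ is defined over $\Q$, and its kernel is $H^1(V,\Q)$. By Lemma~\ref{invariants} it is injective on $I$. Since $\gamma$ has integral residues, the class $[\gamma]/2\pi i$ is rational. For a suitable integer $m>0$, the function $\exp(m\int\gamma)$ is therefore single valued. It is meromorphic on $V$, nonconstant, and constant along $\cF$. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
The cases $q=0$ and $q=n$ are trivial. Otherwise, $\rho$ becomes trivial on a finite \'etale cover $X_1$. We have $b_1(X_1)=0$, since a character of $\pi_1(X_1)$ of infinite order would induce a representation of $\pi_1(X)$ with infinite image. By Theorem~\ref{closed2}, the general leaves on $X_1$ have Zariski closure of dimension $k$. The same then holds on $X$, and Lemma~\ref{hull} provides the map.
\end{proof}

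\section{The Kodaira--Iitaka Fibration}\label{iitaka-sec}

\noindent We use the following consequence of \cite[Thm.~1.2]{Bou02}. A line bundle on a compact K\"ahler manifold is big if it has a singular metric whose curvature current is positive everywhere, and is smooth and positive definite on some open set.

\begin{proof}[Proof of Theorem~\ref{criterion}]
If $q=0$, then $L$ is unitary flat, hence torsion. If $q=n$, then $L$ is big. In both cases all three statements hold. Let $0<q<n$. Clearly (i) implies (ii), and (ii) implies (iii) by Lemma~\ref{sections}.

Assume (iii). The numbers $\kappa$ and $\nu$ are invariant under finite \'etale covers. So we may assume that $\rho$ is trivial and $b_1(X)=0$. Then $\cF$ is induced by $\pi:\widehat X\to Y$, with $\dim Y=q$. We keep the notation $L$, $\theta$ on $\widehat X$.

On a fiber $V$ over $Y^\circ$ the bundle $L$ is unitary flat. A cylinder swept out by loops in fibers has $\theta$-area zero, so the holonomy character of $L|_V$ is locally constant on $Y^\circ$. It is therefore a $\pi_1(Y^\circ)$-invariant element of the compact Lie group $\operatorname{Hom}(H_1(V,\mathbb Z),U(1))$. By Lemma~\ref{invariants} the invariant elements form a finite group. Hence some multiple $mL$ is trivial on all these fibers.

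Let $A$ be the line bundle $(\pi_*\mathcal O(mL))^{**}$ on $Y$. Over $Y^\circ$ we have $mL=\pi^*A$, and the metric descends to $A$. Its curvature is semipositive, and is positive definite on a nonempty open set. We extend this metric to $Y$.

Let $E=\{t=0\}$ be a divisorial component of $Y\setminus Y^\circ$. Near a general point of $E$ write $\pi^*E=\sum d_iE_i$. Let $e$ be a generator of $A$, and suppose that $e$ vanishes to order $o_i$ along $E_i$ as a section of $mL$. The norm $|e|$ is constant on smooth fibers. Computing it near a general point of $E_i$ shows that it is comparable to $|t|^{o_i/d_i}$. So $\lambda=o_i/d_i$ does not depend on $i$.

Replace $m$ by $dm$, where $d$ is divisible by all the $d_i$, for all $E$. The new generator is $e^d/t^{d\lambda}$, and its norm is bounded above and below. Thus the plurisubharmonic weights extend across the general points of $E$, and then across the remaining set of codimension two. It follows that $A$ is big.

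A section of $jA$ gives a section of $jmL$ outside the preimage of a subset of $Y$ of codimension two. By the choice of the model, the image of this preimage in $X$ has codimension at least two. So the section extends to $X$. Hence $\kappa(L)\geq q$, which proves (i). By Lemma~\ref{sections} the leaves lie in the fibers of the Kodaira--Iitaka fibration, and they have the same dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Combine Proposition~\ref{adjoint} and Theorem~\ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ricci}]
Let $X$ have a K\"ahler metric with $\operatorname{Ric}\geq0$. By the structure theorem of \cite{CDP15}, its universal cover splits holomorphically and isometrically as $\C^d\times Y\times Z$. Here $Y$ is compact, simply connected and Ricci flat, and $Z$ is rationally connected, hence projective and simply connected.

If the metric is real analytic, then its restriction to $Z$ gives a real analytic metric of semipositive curvature on $-K_Z$. By Theorem~\ref{main}, $-K_Z$ is abundant. Now we use Kawamata's theorem \cite[Thm.~6.1]{Kaw85}: a nef divisor $H$ on $Z$ is semiample if $H-K_Z$ is nef and abundant, $\nu(2H-K_Z)=\nu(H-K_Z)$ and $\kappa(2H-K_Z)\geq0$. Taking $H=-K_Z$ shows that $-K_Z$ is semiample. If $\pi_1(X)$ is finite, then $Y\times Z\to X$ is finite \'etale, and so $-K_X$ is semiample.

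Conversely, let $-mK_Z$ be globally generated. An $L^2$-orthonormal basis of sections defines a real analytic volume form on $Z$ with semipositive Ricci form. It is invariant under all holomorphic isometries. Multiply it by the Ricci flat volume form of $\C^d\times Y$. Deck transformations preserve the de Rham splitting into $\C^d\times Y$ and $Z$, so the product descends to $X$. If instead we are given that $-K_X$ is semiample, a generating set of sections gives such a volume form on $X$ directly.

By Yau's theorem, a constant multiple of this volume form is the volume form of a K\"ahler metric. That metric has $\operatorname{Ric}\geq0$. It is real analytic by elliptic regularity for the Monge--Amp\`ere equation.
\end{proof}

\section{Examples and a remaining question}

\noindent Real analyticity cannot be weakened to smoothness in Theorems~\ref{main} and \ref{ricci}. This is shown by the blow up of nine points discussed in the introduction.

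A hypothesis on the fundamental group is also necessary. Let $Q$ be a non-torsion line bundle of degree zero on an elliptic curve, and let $X=\mathbb P(\mathcal O\oplus Q)$. The fiberwise Fubini--Study metric on $-K_X$ is real analytic and semipositive. Its null foliation is the holomorphic foliation given by the flat unitary connection. But $\kappa(-K_X)=0<1=\nu(-K_X)$.

Null foliations which are not holomorphic do occur. Take a non-isotrivial family of abelian varieties over a compact Shimura curve, and a symmetric relatively ample line bundle which is trivial along the zero section. Its canonical metric is real analytic and semipositive. The leaves of the null foliation are the local sections with constant real coordinates with respect to the period lattice, and they do not vary holomorphically \cite{Mok91}.

In this last example the fundamental group is infinite. We do not know whether the null foliation of a real analytic semipositive form can fail to be holomorphic on a simply connected manifold. If it cannot, then Theorem~\ref{criterion} shows that hypotheses (i) and (ii) can be removed from Theorem~\ref{main}.

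\end{document}
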